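\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\DeclareMathOperator{\sech}{sech}

\title{\bf Catenoids and the Iterated Logarithm at Singularities of Inverse Mean Curvature Flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the singularity of Inverse Mean Curvature Flow on every $H>0$ rotationally symmetric embedded torus in $\R^3$. The flow converges in $C^\infty$ at the singular time $T$, and the limit contains exactly one marginally stable catenoid band. The speed is asymptotic to $\sqrt{\log|\log(T-t)|/(T-t)}$ times an explicit Jacobi field. We then drop all symmetry. For closed hypersurfaces of dimension $2\le n\le 6$, every singularity creates a minimal set of positive measure which is not strictly stable, and the speed blows up at least at this rate along a sequence of times. As a consequence, every $H>0$ surface in $\R^3$ with Willmore energy at most $6\pi$ flows smoothly for all time and becomes round.
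\end{abstract}

\section{Introduction}

Let a thin round torus in $\R^3$ expand with normal speed $1/H$. Its hole narrows, and in finite time the mean curvature near the inner ring falls to zero and the motion stops. This is the model singularity of Inverse Mean Curvature Flow (IMCF),
\begin{equation}\label{imcf}
\frac{\partial F}{\partial t}=\frac1H\,\nu .
\end{equation}
Here $F:N\times[0,T)\to\R^{n+1}$ is a family of immersions of a closed connected $n$-manifold, the sum $H$ of the principal curvatures of $N_t=F_t(N)$ with respect to $\nu$ is positive, and $T=T_{\max}$ is the maximal time of existence. Star-shaped hypersurfaces never become singular \cite{Ger,Urb}. In general, Huisken and Ilmanen proved that $T<\infty$ forces $\inf H=0$ \cite[Corollary 2.3]{HI08}. Their weak solutions \cite{HI01} are allowed to jump, and the weak flow of the thin torus jumps before the classical singularity is reached.

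Harvie \cite{H1} discovered that on a rotationally symmetric torus the second fundamental form $A$ stays bounded, so that a subsequence of the $N_t$ has a $C^1$ limit. He observed that the unbounded speed obstructs the usual route to higher regularity, and he asked what happens without symmetry. This leaves three questions about the singularity itself. Is the limit smooth? Where does $H$ vanish? How fast does it get there? For tori we answer all three. We write
\[
s=T-t,\qquad \Lambda=\log\log(1/s),
\]
and denote by $x$ the coordinate along the axis of rotation and by $r$ the distance from it.

\begin{theorem}\label{main}
Let $N_0\subset\R^3$ be an $H>0$ rotationally symmetric embedded torus and $F$ the maximal solution of \eqref{imcf} starting from it.
\begin{enumerate}
\item[(i)] As $t\to T$, the maps $F_t$ converge in $C^\infty$ to a smooth embedding $F_T$.
\item[(ii)] The mean curvature of $F_T$ vanishes exactly on one catenoid band. After a translation this band is $x=a_0z$, $r=a_0\cosh z$, $z_-\le z\le z_+$, where $z_-<0<z_+$ and
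\[
\coth z_- -z_-=\coth z_+-z_+=:\zeta_0 .
\]
\item[(iii)] Let $z_*=\max|z_\pm|$. Let $\varphi=1-(z+\zeta_0)\tanh z$ on the band and $\varphi=0$ elsewhere. Then, as $t\to T$,
\[
\frac{\min_{N_t}r-a_0}{\sqrt{s\Lambda}}\to 2a_0\sinh z_*,\qquad
\sqrt{\frac s\Lambda}\;\frac1H\to a_0\sinh(z_*)\,\varphi\quad\text{uniformly}.
\]
\end{enumerate}
\end{theorem}

The condition in (ii) is Lindel\"of's criterion \cite{Lin} for the band to be marginally stable, and $\varphi$ is its Jacobi field. If $N_0$ is also symmetric under $x\mapsto-x$, then $z_*\tanh z_*=1$ and $\min H\sim0.66\ldots\,a_0^{-1}\sqrt{s/\Lambda}$. By (i), every derivative of $A$ stays bounded, although the flow cannot be continued.

The speed $u=1/H$ solves $\partial_tu=u^2(\Delta u+|A|^2u)$. Blow-up for the model equation $u_t=u^2(\Delta u+u)$ was studied by Friedman and McLeod \cite{FM} and Winkler \cite{Win}. In one variable the model describes cusps in curve shortening \cite{Ang}, and the closest precedent for (iii) is the work of Angenent and Vel\'azquez \cite{AV}, who found the same rate for a class of symmetric locally convex curves. We replace the torus by the curve of its tangent catenoids, which also forms a cusp. We analyze this cusp with a Harnack inequality in the spirit of \cite{And,Ham,LY86} and with barriers like those in Petrovskii's test for the heat equation \cite{Pet}. No condition on the initial curve is needed.

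The minimal piece and the iterated logarithm do not come from the symmetry. Let $V(t)=\int_t^T\int_{N_{t'}}H^{-1}\,d\mu\,dt'$ be the volume swept out after time $t$.

\begin{theorem}\label{general}
Let $2\le n\le6$, and let $F$ be any closed immersed solution of \eqref{imcf} with $T<\infty$. After reparametrization, $N_t$ converges in $C^1$ to a $C^{1,1}$ immersion $N_T$, and the following hold.
\begin{enumerate}
\item[(i)] The set $Z\subset N_T$ where $H=0$ has positive measure and is not strictly stable: some nonzero $\psi\in W^{1,2}(N_T)$ vanishes a.e.\ outside $Z$ and satisfies $\int|\nabla\psi|^2\le\int|A|^2\psi^2$.
\item[(ii)] The singularity is never of the self-similar size $V\approx\sqrt s$. More precisely,
\[
\lim_{t\to T}\frac{V}{\sqrt s}=\infty,\qquad \limsup_{t\to T}\frac{V}{\sqrt{s\Lambda}}>0,\qquad
\limsup_{t\to T}\sqrt{\frac s\Lambda}\,\max_{N_t}\frac1H>0 .
\]
\end{enumerate}
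\end{theorem}

The rate in (ii) is sharp by Theorem \ref{main}. Without symmetry we prove neither a matching upper bound nor that $Z$ has interior. Part (i) is nevertheless enough to exclude singularities by an energy condition. The global existence criteria known to us assume star-shapedness or rotational symmetry \cite{Ger,Urb,H3}.

\begin{corollary}\label{willmore}
If a closed connected immersed surface $N_0\subset\R^3$ has $H>0$ and $\frac14\int H^2\,d\mu\le6\pi$, then $T=\infty$ and $e^{-t/2}N_t$ converges smoothly to a round sphere.
\end{corollary}

In Section 2 we show that blow-up of the speed requires a minimal set which is not strictly stable, and we locate this set on the torus. Section 3 proves the Harnack estimate. In Section 4 we rescale the cusp and obtain Lindel\"of's condition. Section 5 finds the rate, and Section 6 completes the proof of Theorem \ref{main}. Theorem \ref{general} and Corollary \ref{willmore} are proved in Section 7.

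\section{Locating the Singularity}

We begin with facts that need no symmetry. Throughout, $T<\infty$ and $u=1/H$, so $u$ is unbounded. Constants $c,C>0$ may depend on the solution but not on $t$, and $o(1)$ refers to $t\to T$. We have \cite{HI08}
\begin{equation}\label{evol}
\partial_t\,d\mu=d\mu,\qquad \partial_tH=-\Delta u-|A|^2u ,
\end{equation}
and the maximum principle bounds $H$ and $|F|$. Since $\frac d{dt}\int\langle F,\nu\rangle=(n+1)\int u$, the volume $V(t)$ is finite. The map $F$ is a local diffeomorphism on $N\times[0,T)$, to which we give the induced flat metric. In this metric the gradient of $t$ is $H\nu$, we have $\operatorname{div}\nu=H$, and $V(t)$ is the volume of $N\times[t,T)$.

\begin{lemma}\label{lift}
Let $\eps\le\eps_0(n)$, and suppose that $\nu$ oscillates by at most $\eps$ on every intrinsic ball of radius $4\rho$ in $N_t$, for $t_1\le t\le t_2$. Fix $(p,t_*)\in N\times[t_1,t_2]$ and put $e=\nu(p,t_*)$. Then the line $y\mapsto F(p,t_*)+ye$ lifts to a curve through $(p,t_*)$ which continues, in each direction, until $|y|=\eps\rho$ or $t\in\{t_1,t_2\}$. The flow surface through the point with parameter $y$ contains the graph of a function $f_y$ over $B_\rho\subset e^\perp$, where $|Df_y|\le C(n)\eps$ and $f_y$ increases with $y$.
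\end{lemma}

\begin{proof}
While $|\nu-e|\le1/10$ along the lift, the graphs exist and $Df_y$ oscillates by at most $C\eps$. They increase with $y$ because the flow moves in the direction of $\nu$. So $f_y-f_0$ has one sign on $B_\rho$ and equals $y$ at the center, which forces $\rho|Df_y(0)|\le|y|+C\eps\rho$. For $|y|\le\eps\rho$ this improves the assumed bound to $C\eps$, and the lemma follows by continuity.
\end{proof}

\begin{lemma}\label{limit}
Suppose $|A|$ is bounded. For $t_*$ close to $T$, the $N_t$ with $t\ge t_*$ are normal graphs over $N_{t_*}$ of functions $f(\cdot,t)$ which increase with $t$ and are bounded in $C^2$. Hence they converge in $C^1$ to a $C^{1,1}$ immersion $N_T$. Both $H$ and $H^2-|A|^2$ converge weakly-$*$ in $L^\infty$ to the corresponding quantities on $N_T$.
\end{lemma}

\begin{proof}
Lemma \ref{lift} applies with fixed $\eps$ and $\rho$, and we may assume $\eps\rho|A|\le1/2$. If an outward normal line from $N_{t_*}$ lifted as far as $y=\eps\rho$, the region between $f_0$ and $f_{\eps\rho}$ would give $V(t_*)\ge c$. So for $t_*$ near $T$, each lifted line crosses every later $N_t$ once, almost orthogonally. The resulting map $N\to N$ is a local diffeomorphism homotopic to the identity, hence a diffeomorphism. The bound on $|A|$ controls $D^2f$. Finally, $H$ and $H^2-|A|^2$ are combinations of minors of $D^2f$ with coefficients depending continuously on $(p,f,Df)$, and minors are weakly continuous.
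\end{proof}

We use this parametrization to compare different times. Write $Q(\psi)=\int(|\nabla\psi|^2-|A|^2\psi^2)\,d\mu$.

\begin{proposition}[Formation of a Minimal Piece]\label{piece}
Suppose $|A|$ is bounded. Let $\Omega\subset N$ be open, and suppose $u$ is bounded near $\partial\Omega$ but not on $\Omega$. Then:
\begin{enumerate}
\item[(a)] There are $t_j\to T$ and $k_j\to\infty$ such that $\Omega\cap\{u(\cdot,t_j)>k_j\}$ has measure at least $c$.
\item[(b)] There is a nonzero $\psi\ge0$ in $W^{1,2}(N_T)$ which vanishes a.e.\ outside $\Omega\cap\{H=0\}$ and has $Q(\psi)\le0$. It is rotationally symmetric if the flow and $\Omega$ are.
\end{enumerate}
\end{proposition}

\begin{proof}
(a) Choose $(p_j,t_j')$ at which $u$ equals $M_j=\max_{\overline\Omega\times[t_*,t_j']}u\to\infty$. Let $v=(u/M_j-\frac12)_+^3$ on $\Omega$ and $v=0$ elsewhere. In the time variable $M_j^2(t-t_j')\le0$,
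\[
\partial_tv-\alpha\Delta v-\beta\cdot\nabla v\le C\,\mathbf 1_{\{v>0\}},\qquad \tfrac14\le\alpha\le1,\quad|\beta|\le C .
\]
The local maximum principle \cite[Chapter VII]{Lie} bounds $v(p_j,0)=1/8$ by $C$ times the $L^{n+1}$ norm of $\mathbf 1_{\{v>0\}}$ on $N\times[-1,0]$. This gives (a) with $k_j=M_j/2$.

(b) For large $k$, put
\[
\psi_k=(u-k)_+\mathbf 1_\Omega,\qquad B(t)=e^{-t}\int_\Omega\int_0^u\frac{(y-k)_+}{y^2}\,dy\,d\mu .
\]
By \eqref{evol}, $e^tB'=-Q(\psi_k)+k\int|A|^2\psi_k$. By (a), $B$ is unbounded, so there is a time $t>T-1/k$ with $B'\ge0$ and $B\ge k$. At that time $\int\psi_k\ge kB\ge k^2$, and therefore
\[
Q(\psi_k)\le Ck\|\psi_k\|_2\le Ck^{-1}\|\psi_k\|_2^2 .
\]
Normalize $\|\psi_k\|_2=1$. A subsequence converges to some $\psi$, weakly in $W^{1,2}$ and strongly in $L^2$. Since $H\le1/k$ where $\psi_k\neq0$, Lemma \ref{limit} gives $\int_{N_T}H\psi^2=0$. Writing $|A|^2=H^2-(H^2-|A|^2)$, it also gives $\int|A|^2\psi_k^2\to\int_{N_T}|A|^2\psi^2$. Hence $Q(\psi)\le0$.
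\end{proof}

From here to the end of Section 6, $N_0$ is a torus as in Theorem \ref{main}. We use the following results of \cite[Theorems 1.1, 2.2 and 4.2]{H1}. The time $T$ is finite, $|A|$ is bounded, $r\ge c$, and the $C^1$ limit is embedded. The generating curve of $N_t$ consists of a lower graph $r=w(x,t)$, on which $\nu$ points toward the axis, and an upper graph, on which it points away.

Since $H>0$, the lower graph is strictly convex. We parametrize it by $z\in\R$, where $w_x=\sinh z$. Its tangent catenary at the point $z$ is $r=a\cosh((x-b)/a)$, where $a(z,t)$ and $b(z,t)$ are defined by
\[
w=a\cosh z,\qquad x=b+az .
\]
The rotationally symmetric Jacobi fields of a catenoid are the solutions of $\cL J=0$, where $\cL=\partial_z^2+2\sech^2z$. They are spanned by
\[
J_1=\tanh z,\qquad J_2=1-z\tanh z,\qquad\text{with } J_2J_1'-J_1J_2'=1 .
\]
As $\nu=(\tanh z,-\sech z)$, the support function $P=\langle F,\nu\rangle$ satisfies $P=bJ_1-aJ_2$ and $P_z=bJ_1'-aJ_2'$. Setting $\sigma=-\cL P$, we obtain
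\begin{equation}\label{ab}
a=J_1P_z-J_1'P,\qquad a_z=-\sigma J_1,\qquad b_z=-\sigma J_2,\qquad x_z=a-\sigma .
\end{equation}
The principal curvatures are $1/(x_z\cosh^2z)$ and $-1/(a\cosh^2z)$. So at fixed $z$ the flow reads
\begin{equation}\label{P}
P_t=u=\cosh^2z\Big(\frac{a^2}\sigma-a\Big).
\end{equation}
On compact $z$-intervals, $\sigma>0$ and $a-\sigma\ge c$, because $H>0$ and $|A|\le C$. In particular
\begin{equation}\label{usigma}
c\le u\sigma=a(a-\sigma)\cosh^2z\le C .
\end{equation}
There $P$ is increasing in $t$ and bounded in $C^2$. Hence $P$, $a$ and $b$ converge locally uniformly as $t\to T$.

Equation \eqref{P} degenerates when $\sigma\to0$, but a change of variable makes it uniformly parabolic.

\begin{lemma}\label{interior}
Let $\cL J=0$, let $K$ be a compact interval on which $J\ne0$, and put $X=JP_z-J'P$, so that $X_z=-J\sigma$. Let $\rho\le1$, and suppose that $X(K,t)\supset[X_0-\rho,X_0+\rho]$ for all $t\in[t_0-\rho^2,t_0]$. Then the inverse function $z(X,t)$ satisfies $|\partial_X^jz(X_0,t_0)|\le C_j\rho^{-j}$ for all $j\ge1$.
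\end{lemma}

\begin{proof}
Choose a solution $\tilde J$ with $\tilde JJ'-J\tilde J'=1$. Regard $Y=\tilde JP_z-\tilde J'P$ as a function of $(X,t)$. Then $P=YJ-X\tilde J$, and so
\begin{equation}\label{Y}
Y_X=\frac{\tilde J}J,\qquad Y_{XX}=\frac1{\sigma J^3},\qquad Y_t=\frac uJ=\cosh^2z\Big(a^2J^2Y_{XX}-\frac aJ\Big).
\end{equation}
Here $z$ is a smooth function of $Y_X$, and $a$ is a linear function of $(X,Y)$. Thus $Y$ has bounded gradient and solves a uniformly parabolic quasilinear equation with smooth coefficients. Rescale parabolically by $\rho$ and apply the interior estimates \cite{Lie}.
\end{proof}

By \eqref{ab}, $a$ increases for $z<0$ and decreases for $z>0$. It tends to $0$ as $|z|\to\infty$. Put
\[
a_0=a(0,T),\qquad I=[z_-,z_+]=\{z:a(z,T)=a_0\}.
\]
On $I$ we have $\sigma(\cdot,T)=0$, so $b(\cdot,T)$ is constant there. We translate so that this constant is $0$. Then $I$ parametrizes a band of the catenoid $r=a_0\cosh(x/a_0)$ in $N_T$.

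\begin{proposition}\label{locate}
We have $z_-<0<z_+$. On compact subsets of the complement of the band, $u$ and all derivatives of $A$ are bounded up to time $T$.
\end{proposition}

\begin{proof}
If $z_0>z_+$, there are $0<z_1<z_0<z_2$ with $a(z_1,T)>a(z_0,T)>a(z_2,T)$. Lemma \ref{interior} with $J=J_1$ and $X=a$ shows that $\sigma\ge c$ near $z_0$, and that all derivatives of $P$ are bounded there. The same holds for $z_0<z_-$.

Let $\Omega$ be either $N$ or the complement of a slightly enlarged band, and suppose $u$ is unbounded on $\Omega$. The function $\psi$ of Proposition \ref{piece} is rotationally symmetric, hence continuous. Some component $\Gamma$ of $\{\psi>0\}$ has $Q(\psi\mathbf 1_\Gamma)\le0$. This component is minimal and cannot be flat, so it is a catenoid band. By Sturm's theorem, $\overline\Gamma$ contains two zeros of a nontrivial rotationally symmetric Jacobi field, on opposite sides of the neck.

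We claim that $\nu$ points toward the axis on $\Gamma$. Suppose not. Write the catenary as $r=v(x)$, and let $x_\pm$ be the two zeros. The Jacobi field is a multiple of the support function about some point of the axis, which for this argument we take as origin. Then $x_-<0<x_+$, and the tangent lines at $x_\pm$ pass through the origin. By convexity, the catenaries $v_\lambda(x)=\lambda v(x/\lambda)$ satisfy $v_\lambda(x_\pm)\ge v(x_\pm)$. The upper graphs increase to $v$ on $[x_-,x_+]$, so $w(\cdot,t)<v$ there for some $t<T$. Since $v_\lambda(0)\to0$ as $\lambda\to0$, some $v_\lambda$ touches $w(\cdot,t)$ from above at an interior point. There $H\le0$, a contradiction.

So $\Gamma$ lies in the limit of the lower graphs, and hence in the band given by $I$. For $\Omega=N$ this shows $z_-<0<z_+$. For the other choice of $\Omega$ it is absurd, so $u$ is bounded there. Where $u$ is bounded, $f$ solves a uniformly parabolic equation which is convex in $D^2f$, and interior estimates give the remaining bounds.
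\end{proof}

\section{A Harnack Estimate on the Speed}

Fix a compact interval $\hat I$ with $I$ in its interior. The advantage of the variable $z$ is that the right side of \eqref{P} is a convex function of $P$.

\begin{lemma}\label{mono}
There is $C$ such that $e^{Ct}u(z,t)$ is nondecreasing in $t$ for each $z\in\hat I$.
\end{lemma}

\begin{proof}
The quantities $a$ and $\sigma$ depend linearly on $P$, and $a^2/\sigma-a$ is convex in $(a,\sigma)$ for $\sigma>0$. Differentiating \eqref{P} once in $t$ shows that $u$ solves the linearized equation, which is parabolic. Differentiating twice shows that $u_t$ is a supersolution. By Proposition \ref{locate}, $u_t+Cu\ge0$ on the parabolic boundary of $\hat I\times[0,T)$ for large $C$. Apply the maximum principle.
\end{proof}

The plane curve $z\mapsto(a,b)$ is forming a cusp, since at time $T$ it sends all of $I$ to one point. Put
\[
m=a_0-a,\qquad \ell(t)=a(0,t)-a_0=\min_{N_t}r-a_0,\qquad R(t)=\ell/\sqrt s .
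\]
The function $\ell$ decreases strictly to $0$. The curve has a tip at $m=-\ell$, where $z=0$. The parts $\pm z>0$ are two \emph{sheets}, on which we write $z=z^\pm(m,t)$ and $b=b^\pm(m,t)$ for $m>-\ell$. At time $T$ these functions are defined and smooth for $m>0$, and $z^\pm(m,T)\to z_\pm$ as $m\to0$. Fix $m_1>0$ so that $z^\pm\in\hat I$ for $m\le2m_1$ and $t$ near $T$.

Let $\zeta(z)=J_2/J_1=\coth z-z$, which decreases on each half-line, and let $g=u/|\tanh z|$. We write $g^\pm$ for $g$ on the two sheets. By \eqref{Y} with $J=J_1$,
\begin{equation}\label{sheets}
b^\pm_m=-\zeta(z^\pm),\qquad b^\pm_{mm}=\frac1{\sigma J_1^3},\qquad b^\pm_t=\pm g^\pm .
\end{equation}
So $b^+$ is convex in $m$ and increasing in $t$, while $b^-$ is concave and decreasing. Since $g\,|dm|=u\sigma\,|dz|$, \eqref{usigma} gives
\begin{equation}\label{L1}
\int_{-\ell}^{m_1}g^\pm\,dm\le C\quad(t\le T),\qquad \int_0^{m_1}|b^\pm(m,T)-b^\pm(m,t)|\,dm\le Cs .
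\end{equation}

Integrating Lemma \ref{mono} along a path shows that the large speed near the tip is felt all along the sheets. We state this for the sheet $+$. The other sheet is identical.

\begin{proposition}[Gaussian Lower Bound]\label{gauss}
Fix $0<\eps<z_+/2$. Let $t$ be close to $T$ and $t<t'\le T$. Let $(m,t')$ be a point of the sheet with $m\le m_1$ and $z\ge z_+-\eps$. Then
\[
g^+(m,t')\ge\frac{c(\eps)}{\ell(t)+\sqrt s}\exp\Big(-\frac{(m+\ell(t))^2}{4\underline D\,(t'-t)}\Big).
\]
Here $\underline D\ge c(\eps)$ is the infimum of $a(a-\sigma)\sinh^2z$ over the part of the segment from $(-\ell(t),t)$ to $(m,t')$ where $z\ge z_+-2\eps$.
\end{proposition}

\begin{proof}
Let $\mu=m(z_+-\eps,t)$. If $\mu>0$, then $b^+(\cdot,T)-b^+(\cdot,t)$ is nonnegative on $(0,\mu)$ and has slope at least $\zeta(z_+-\eps)-\zeta(z_+)>0$. So $\mu\le C\sqrt s$ by \eqref{L1}. In every case,
\[
\int_{z_+-2\eps}^{z_+-\eps}\sigma J_1\,dz\le\mu+\ell\le C(\ell+\sqrt s).
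\]
Hence $u(z',t)\ge c/(\ell(t)+\sqrt s)$ for some $z'\in[z_+-2\eps,z_+-\eps]$. By Lemma \ref{mono}, this bound persists at $z'$ for all later times.

At fixed $z$ we have $m_t=-J_1^2g_z$, and $m_z=\sigma J_1$. So along a path in the $(m,t)$-plane with velocity $\dot m$, Lemma \ref{mono} gives
\[
\frac d{dt}\log g\ge-C+\frac{g_z(\dot m+J_1^2g_z)}{u\sigma}\ge-C-\frac{\dot m^2}{4a(a-\sigma)\sinh^2z}.
\]
The segment in the statement must meet the curve $z=z'$. Integrate from the last point where it does so.
\end{proof}

\begin{corollary}\label{sum}
Let $s_k\to0$ with $s_{k+1}\le s_k/4$, and put $R_k=R(T-s_k)$. Then
\[
\sum_k\frac1{1+R_k}\exp\Big(-\frac{(R_k+2)^2}{4\underline D_k}\Big)<\infty,
\]
where $\underline D_k\ge c$ is the infimum of $\underline D$ for $t=T-s_k$, $t'=T$ and $\sqrt{s_k}\le m\le2\sqrt{s_k}$. In particular, $R(t)\to\infty$ as $t\to T$.
\end{corollary}

\begin{proof}
Integrate Proposition \ref{gauss} over the non-overlapping intervals $[\sqrt{s_k},2\sqrt{s_k}]$ and use \eqref{L1} at time $T$. If $R$ were bounded along a sequence of times, the series would diverge for a subsequence.
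\end{proof}

\section{Rescaling the Cusp}

We now know that the length $\ell$ of the cusp is much larger than the parabolic scale $\sqrt s$. We compare this length with the area between the sheets. Let
\[
\delta(m,t)=b^--b^+,\qquad \cA(t)=\int_{-\ell}^0\delta\,dm .
\]
The gap $\delta$ is concave in $m$ and decreasing in $t$. It vanishes at the tip, and $\delta(0,t)\to0$ as $t\to T$. Hence $\delta\ge0$ on $[-\ell,0]$. For each $m\le0$, $\delta(m,t)$ is the integral of $g^++g^-$ over the time remaining until the tip reaches $m$. Therefore
\begin{equation}\label{area}
\cA(t)=\int_t^T\int_{z^-(0,t')}^{z^+(0,t')}u\sigma\,dz\,dt'\le Cs .
\end{equation}

\begin{proposition}\label{shape}
We have $\zeta(z_+)=\zeta(z_-)=:\zeta_0$, and $b^\pm+\zeta_0m=o(\ell)$ uniformly on $[-\ell,0]$. For each $\theta\in(0,1)$, $z^\pm(m,t)\to z_\pm$ uniformly on $|m|\le\theta\ell$, and for $t$ near $T$,
\begin{equation}\label{der}
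|\partial_m^jz^\pm|\le\frac{C_j(\theta)}{(\ell+|m|)^j},\qquad g^\pm\le\frac{C(\theta)}{\ell+|m|}\qquad\text{on }[-\theta\ell,m_1].
\end{equation}
\end{proposition}

\begin{proof}
Put $B_t^\pm(y)=b^\pm(\ell y,t)/\ell$ for $y\ge-1$. Since $s/\ell^2\to0$, \eqref{L1} shows that $B^\pm_t\to-\zeta(z_\pm)y$ in $L^1_{\rm loc}(0,\infty)$. By convexity and concavity, the convergence holds in $C^1_{\rm loc}(0,\infty)$. So $B_t^+$ lies above, and $B_t^-$ below, a tangent line with bounded coefficients. As $B_t^+\le B_t^-$ on $[-1,0]$, both are bounded on $[-1,1]$. Their slopes are then bounded on $[-\theta,1]$, which means $|z^\pm|\ge c(\theta)$ for $m\ge-\theta\ell$.

This holds for all $\theta<1$, and $\ell$ is larger at earlier times. So Lemma \ref{interior} applies with $X=a$ and $\rho=c(\ell+|m|)$, and gives \eqref{der}. Consequently the $B_t^\pm$ subconverge smoothly on $(-1,\infty)$. The two limits agree on $(-1,0)$, because $\cA/\ell^2\to0$. One is convex and the other concave, so they are affine there. Smoothness at $y=0$ now forces $\zeta(z_+)=\zeta(z_-)$, and both limits equal $-\zeta_0y$. The estimate up to the tip follows from $B_t^+\le B_t^-$ and the tangent lines at $y=0$.
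\end{proof}

Since $\int_I\sigma\,dz\to0$, we may now sharpen \eqref{area} to
\begin{equation}\label{area2}
\cA=(c_I+o(1))\,s,\qquad c_I=a_0^2\int_I\cosh^2z\,dz .
\end{equation}
The opening of the final cusp is measured by
\[
\omega(m)=-\delta_m(m,T),\qquad m>0 .
\]
This function is positive and increasing, and $\omega(0+)=0$. By \eqref{sheets} and \eqref{usigma},
\begin{equation}\label{dmm}
0<-\delta_{mm}\le C(\theta)(g^++g^-)\qquad\text{on }[-\theta\ell,m_1],\quad t\le T .
\end{equation}
The next lemma says that the cusp cannot close up too quickly.

\begin{lemma}\label{opening}
\begin{enumerate}
\item[(a)] For fixed $\eta>0$, we have $\delta(\eta\ell,t)\le o(s/\ell)$ and $-\delta_m(\eta\ell,t)=\omega(\eta\ell)+o(R^{-2})$.
\item[(b)] $\liminf_{t\to T}R^2\omega(\ell)\ge2c_I$.
\item[(c)] The function $g^+(m,T)+g^-(m,T)$ is unbounded as $m\to0$.
\end{enumerate}
\end{lemma}

\begin{proof}
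(a) Let $\mu=\eta\ell(t)$. For $m\in[0,2\mu]$ and $t'\in[t,T)$, Proposition \ref{shape} and monotonicity in $m$ give $z^\pm=z_\pm+o(1)$. Interpolating with \eqref{der}, we get $\partial_m^jz^\pm=o(\mu^{-j})$ at $(\mu,t')$. By \eqref{Y}, $g^\pm=o(\mu^{-1})$ and $g^\pm_m=o(\mu^{-2})$ there. Integrate $\delta_t=-g^+-g^-$ and its $m$-derivative over $[t,T]$, and use $\delta(\mu,T)\le0$.

(b) The concave function $\delta(\cdot,t)$ lies below its tangent line at $\eta\ell$. For $\eta\le1$, part (a) therefore gives $\cA\le(\frac12+\eta)\ell^2\omega(\ell)+o(s)$. Compare with \eqref{area2} and let $\eta\to0$.

(c) Otherwise $u(\cdot,T)$ is bounded on $\hat I\setminus I$. By Lemma \ref{mono} and continuity, $u(z_\pm,t)\le C$ for all $t$. Hence
\[
P(z_\pm,t)=P(z_\pm,T)+O(s)=-a_0J_2(z_\pm)+O(s).
\]
At $z=z_\pm$ we have $P/J_1=b+\zeta_0m-\zeta_0a_0$, so $b+\zeta_0m=O(s)$ there. These points are the minimum of $b^++\zeta_0m$ and the maximum of $b^-+\zeta_0m$. Thus $\delta\le Cs$ and $\cA\le Cs\ell$, which contradicts \eqref{area2}.
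\end{proof}

\section{The Rate of Blow-Up}

Two effects determine the rate. A narrow cusp must be long, by Lemma \ref{opening}(b). On the other hand, the tip of a long cusp has only a Gaussian influence on the final opening. Put $D=a^2\sinh^2z$ and $D_*=a_0^2\sinh^2z_*$. By \eqref{Y},
\[
b_t=Db_{mm}-a\cosh^2z\coth z
\]
on both sheets. Differentiating in $t$, with $z_t=J_1^2b_{mt}$ and $b_{mm}=1/(\sigma J_1^3)$, we find
\begin{equation}\label{g}
g_t=Dg_{mm}+(2u+3a)g_m .
\end{equation}

\begin{theorem}\label{rate}
As $t\to T$, we have $\ell^2/(s\Lambda)\to4D_*$.
\end{theorem}

\begin{proof}
Fix $\theta\in(0,1)$, on which constants may depend.

\emph{Step 1: a barrier.} Choose $m_0>0$ small and $t_0$ near $T$ so that $\ell_0:=\ell(t_0)\le m_0$ and $D\le D_*/\theta$ in the region
\[
t\ge t_0,\qquad-\theta\ell(t)\le m\le m_0 .
\]
Define $t_k$ by $\ell(t_k)=\ell_k:=\theta^k\ell_0$, and put $\omega_k=\omega(\ell_k)$. By Lemma \ref{opening}(b), we may assume $T-t_k\le\ell_k^2\omega_k/(2\theta c_I)$. Set
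\[
\kappa=\frac{\theta^6c_I}{2D_*},\qquad\lambda_k=\frac{2\kappa}{\theta^2\ell_k\omega_k},\qquad\text{so that}\quad\frac{D_*}\theta\lambda_k^2(T-t_k)\le\frac\kappa{\omega_k}.
\]
For $\eta\in(0,1]$, the functions
\[
\Psi_k=\frac1{\ell_k}\exp\Big(-\eta\lambda_k(m+\theta^2\ell_k)+\frac{D_*}\theta\eta^2\lambda_k^2(t-t_k)\Big)
\]
are convex and decreasing in $m$, and they are supersolutions of \eqref{g} in the region. On its left boundary, for $t_k\le t\le t_{k+1}$, \eqref{der} gives $g\le C/\ell_k\le C\Psi_k$. On the rest of its parabolic boundary, $g\le C$. The maximum principle yields
\begin{equation}\label{barrier}
g^\pm(m,t)\le C+C\sum_{t_k\le t}\frac1{\ell_k}\exp\Big(-\frac\kappa{\omega_k}\Big(2\eta-\eta^2+\frac{2\eta m}{\theta^2\ell_k}\Big)\Big).
\end{equation}

\emph{Step 2: the opening varies slowly.} Take $\eta=1$, $t=T$ and $m\in[\ell_{j+1},\ell_j]$ in \eqref{barrier}. After multiplication by $\ell_j$, the terms with $k>j$ add up to at most
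\[
e^{-\kappa/\omega_j}\sum_{k>j}\theta^{j-k}\exp(-c\theta^{j-k})\le Ce^{-\kappa/\omega_j}.
\]
Using \eqref{dmm}, we obtain
\begin{equation}\label{E}
\ell_jg^\pm(m,T)\le CE_j,\qquad\omega_j-\omega_{j+1}\le CE_j,\qquad E_j:=\theta^j+\sum_{k\le j}\theta^{j-k}e^{-\kappa/\omega_k}.
\end{equation}
Note that $E_j\to0$ and $E_{j+1}=\theta E_j+e^{-\kappa/\omega_{j+1}}$.

Suppose that $E_j>\omega_j^2$ for all large $j$. Then $e^{-\kappa/\omega_j}\le E_j^2$, so $(1-E_{j+1})E_{j+1}\le\theta E_j$. This implies first that $\sum E_j<\infty$, and then that $E_j\le C\theta^j$. By \eqref{E}, $g^\pm(\cdot,T)$ is bounded, contrary to Lemma \ref{opening}(c).

So $E_j\le\omega_j^2$ for some arbitrarily large $j$. For such $j$ we have $\omega_{j+1}\ge\omega_j(1-C\omega_j)$, and hence $E_{j+1}\le\theta\omega_j^2+e^{-\kappa/\omega_{j+1}}\le\omega_{j+1}^2$. By induction,
\begin{equation}\label{slow}
E_j\le\omega_j^2\quad\text{for all large }j,\qquad\omega_{j+1}/\omega_j\to1 .
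\end{equation}

Given a large $j$, let $i$ be the last index with $\theta\omega_i\ge\omega_j$. Then $\theta\omega_i=(1+o(1))\omega_j$, and
\[
(1-\theta)\omega_j\le\omega_i-\omega_j\le C\sum_{k=i}^{j-1}E_k\le C\omega_i^2+Cje^{-\kappa/\omega_i}.
\]
It follows that $\liminf\omega_j\log j\ge\theta\kappa$. Since $\theta$ is arbitrary and $\ell\ge\sqrt s$ for $t$ near $T$,
\begin{equation}\label{omega}
\liminf_{t\to T}\Lambda\,\omega(\ell)\ge\frac{c_I}{2D_*}.
\end{equation}

\emph{Step 3: the upper bound.} Now take $\eta=1-\theta$, $t\in[t_j,t_{j+1}]$ and $m\in[-\theta^3\ell,\ell]$ in \eqref{barrier}. The inner bracket is at least $\eta^2$. By \eqref{slow},
\[
\ell g^\pm\le C\theta^j+C\sum_{k\le j}\theta^{j-k}\omega_k^2\le C\omega(\ell)^2 .
\]
So \eqref{dmm} and Lemma \ref{opening}(a) give $-\delta_m\ge(1-o(1))\omega(\ell)-o(R^{-2})$ on $[-\theta^3\ell,0]$. As $\delta\ge0$ on $[-\ell,0]$, we get
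\[
\cA\ge\tfrac12\theta^6\ell^2\omega(\ell)(1-o(1))-o(s).
\]
Let $\theta\to1$ and use \eqref{area2} and Lemma \ref{opening}(b). The result is
\begin{equation}\label{triangle}
R^2\omega(\ell)\to2c_I .
\end{equation}
Together with \eqref{omega}, this proves $\limsup R^2/\Lambda\le4D_*$.

\emph{Step 4: the lower bound.} For a point $(m,t')$ of a sheet, put $\varrho=\sqrt{T-t'}+\max(m,0)$. Apply Proposition \ref{gauss} with $t=T-4\varrho^2$, and use $R^2\le C\Lambda$. For each small $\eps$, we find that
\begin{equation}\label{small}
\sigma\le\varrho\,|\log\varrho|^{C(\eps)}\qquad\text{if }z\notin(z_-+\eps,z_+-\eps)\text{ and }\varrho\text{ is small}.
\end{equation}
In particular $\sigma\to0$ uniformly on the segments that define $\underline D_k$ in Corollary \ref{sum}. Take $s_k=4^{-k}$, choose the sheet with $|z_\pm|=z_*$, and choose $\eps$ small. Then $\underline D_k\ge\theta D_*$ for large $k$. By \eqref{triangle}, Corollary \ref{sum} gives
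\[
\sum_k\exp\Big(-\frac{c_I}{2\theta^3D_*\,\omega(\ell(T-s_k))}\Big)<\infty .
\]
The terms decrease, so they are eventually less than $1/k$. Since $\log k=\Lambda(s_k)+O(1)$ and $\omega(\ell)$ is monotone in $t$, it follows from \eqref{triangle} that $\liminf R^2/\Lambda\ge4\theta^3D_*$. Let $\theta\to1$.
\end{proof}

\section{Smooth Convergence at $T_{\max}$}

It remains to recover the speed from the motion of the tip and to bound the higher derivatives. The second task depends on the rate. All the scales in the problem differ only by logarithms, while $\sigma$ is polynomially small.

\begin{proposition}\label{profile}
Let $\varphi=J_2-\zeta_0J_1$ on $I$ and $\varphi=0$ elsewhere. Then $2su/\ell\to\varphi$ uniformly on $\hat I$.
\end{proposition}

\begin{proof}
Put $U=P(\cdot,T)-P=\int_t^Tu\,dt'$. The function $P(\cdot,T)+a_0J_2$ vanishes on $I$, and $\cL$ applied to it is nonpositive. So it is nonpositive near $I$, and there
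\[
U\le-a_0J_2-P=-m(J_2-\zeta_0J_1)-(b+\zeta_0m)J_1,
\]
with equality on $I$. Where $m\le0$, Proposition \ref{shape} gives $U\le\ell(\varphi+o(1))$, and Lemma \ref{mono} gives $u\le e^{Cs}U/s$. Where $m\ge0$, we have $u\le C/\ell=o(\ell/s)$. Hence $su/\ell\le\varphi+o(1)$ on $\hat I$.

It is therefore enough to consider compact subsets of the interior of $I$. There $m/\ell\to-1$, so $U=\ell(\varphi+o(1))$. By Theorem \ref{rate}, $\ell(T-\lambda s)/\ell(T-s)\to\sqrt\lambda$ for each $\lambda>0$. Thus the average of $u$ between the times $T-s$ and $T-\lambda s$ is
\[
\frac\ell s\Big(\frac{\varphi}{1+\sqrt\lambda}+o(1)\Big).
\]
By Lemma \ref{mono}, these averages bound $u(\cdot,t)$ from above for $\lambda<1$ and from below for $\lambda>1$, up to a factor $1+o(1)$. Let $\lambda\to1$.
\end{proof}

\begin{proposition}\label{smooth}
Every derivative $\partial_z^j\sigma$ is bounded on $\hat I\times[0,T)$.
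\end{proposition}

\begin{proof}
By Proposition \ref{locate}, we need only consider points $(z_0,t_0)$ at which $\varrho=\sqrt s+\max(m,0)$ is small. By \eqref{small} and Proposition \ref{profile}, $\sigma\le\varrho|\log\varrho|^C$ at every such point. We claim that there is a coordinate $X$ as in Lemma \ref{interior}, with $|J(z_0)|\ge c$, such that
\begin{equation}\label{chart}
|\partial_X^jz|\le C_j\rho^{-j}\quad\text{at }(z_0,t_0),\qquad\rho\ge c\varrho/|\log\varrho| .
\end{equation}

If $m\ge-\ell/2$, this is \eqref{der}. Otherwise $\varrho=\sqrt s$. Choose $J$ with $J(z_0)=1$ and $J'(z_0)=0$, and a fixed $\eta>0$ such that $J\ge\frac12$ on $K=[z_0-2\eta,z_0+2\eta]\subset\hat I$. By Proposition \ref{profile} and Lemma \ref{mono}, $u\le M:=C\ell(t_0)/(T-t_0)$ on $K$ for all $t\le t_0$. Hence $-X_z\ge c/M$. At time $t_0$, the averages of $X$ over $[z_0-2\eta,z_0-\eta]$ and over $[z_0+\eta,z_0+2\eta]$ lie on opposite sides of $X(z_0,t_0)$, at distance at least $c/M$. Since $X_t=Ju_z-J'u$, integration by parts shows that these averages move with speed at most $CM$. So Lemma \ref{interior} applies with $\rho=c'/M$ for small $c'$. By Theorem \ref{rate}, this proves \eqref{chart}.

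Now $\sigma=-1/(Jz_X)$ and $\partial_z=z_X^{-1}\partial_X$. The chain rule and \eqref{chart} give
\[
|\partial_z^j\sigma|\le C_j\,\sigma\,(1+\sigma/\rho)^{2j}\le\varrho\,|\log\varrho|^{C_j},
\]
which is bounded.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Propositions \ref{locate} and \ref{smooth}, and since $x_z\ge c$, all derivatives of the curvature of the generating curves are bounded. So these curves converge smoothly, and the limit is embedded by \cite{H1}. By Proposition \ref{profile} and Theorem \ref{rate}, $\max u$ is integrable in time, so $F_t$ converges pointwise. By \eqref{evol}, the measure $e^{-t}r\,d(\text{arclength})$ on the generating curve is transported by the flow. The parametrization of the curve is thus determined by the position of one point and by a smoothly converging positive density. Hence $F_t$ converges smoothly to an embedding, which is (i).

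Part (ii) follows from Propositions \ref{locate} and \ref{shape}. Part (iii) follows from Theorem \ref{rate}, Proposition \ref{profile} and the bound on $u$ away from the band.
\end{proof}

\section{Singularities Without Symmetry}

We now return to an arbitrary closed solution with $T<\infty$. To apply Section 2 we need a bound on $|A|$, as conjectured for $n=2$ in \cite[Conjecture 6.4]{H1}. It serves here only as a preliminary step, and it is the only place where we use $n\le6$. The proof combines one-sided minimization, as in White's work on mean curvature flow \cite{Whi}, with an interior estimate of the kind found in \cite{EH} and, for weak IMCF, in \cite{Hei}. We quote the following theorem \cite[Theorem 1]{Bel}, due to \cite{SSY} for $n\le5$: for $2\le n\le6$, a properly immersed two-sided stable minimal hypersurface in $\R^{n+1}$ with Euclidean area growth is a union of hyperplanes.

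\begin{lemma}\label{bound}
If $2\le n\le6$, then $|A|$ is bounded on $N\times[0,T)$.
\end{lemma}

\begin{proof}
Otherwise choose $(p_j,t_j)$ at which $|A|$ equals $\max_{N\times[0,t_j]}|A|\to\infty$, and dilate the flow by this factor, leaving time unchanged. On $[0,t_j]$ the dilated flows have $|A|\le1$ and $H\le h_j\to0$. Since $|\nabla t|=H$, time changes by $o(1)$ along curves of bounded length.

Take any pointed $C^{1,\alpha}$ limit $\Sigma$ of time slices with $T/4\le t\le t_j$. It is complete, two-sided and minimal. Before dilation, $H$ and $|N_t|$ were bounded, so the monotonicity formula shows that $\Sigma$ has Euclidean area growth. As its curvature is bounded, it is proper.

We show that $\Sigma$ is stable. By Lemma \ref{lift}, the inward normal segments of a fixed length $y_0$ from $N_t$ lift to $N\times[0,t]$. We may therefore pull back $\nu$ to the collar $N\times[0,y_0]$, where it has length $1$ and divergence $H$. By the divergence theorem, the inward normal graph of a function $0\le\psi\le y_0$ has area at least $|N_t|-Ch_j\int\psi$. Expanding this area and using $|A|\le1$, we get
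\[
Q(\psi)\ge-Ch_j\int\psi-C\int\big(\psi^3+\psi|\nabla\psi|^2+|\nabla\psi|^4\big).
\]
Let $j\to\infty$, using weak lower semicontinuity of $\int|A|^2\psi^2$, and then scale $\psi$ to zero. This proves stability, so $\Sigma$ is a hyperplane.

It follows that for fixed small $\eps$ and any $\rho$, the hypothesis of Lemma \ref{lift} holds on $[T/4,t_j]$ once $j$ is large. Apply the lemma at $(p_j,t_j)$. On the resulting graphs $f_y$, $-\eps\rho\le y\le0$, we have $v:=\langle\nu,e\rangle\ge3/4$. The function $\chi=\rho_1^2-|F-F(p_j,t_j)|^2$, with $\rho_1=\eps\rho/2$, is negative on the bottom graph and on the lateral boundary. Let $\lambda$ be the largest principal curvature, so that $|A|\le C\lambda$, and let $\Box=H^2\partial_t-\Delta$. The evolution equations \cite{HI08} give
\[
\Box\lambda\le|A|^2\lambda,\qquad\Box v=|A|^2v,\qquad\Box\chi\le2n+4\rho_1H\quad\text{where }\chi>0,
\]
the first in the barrier sense. Also $|\nabla v|\le|A|$ and $|\nabla\chi|\le2\rho_1$. At a positive maximum of $\chi\lambda/(v-\frac12)$, and for $\rho_1h_j\le1$, these give
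\[
0\le-|A|^2+C|A|\frac{\rho_1}\chi+C\frac{\rho_1^2}{\chi^2}.
\]
Hence $\chi\lambda\le C\rho_1$ everywhere on the graphs. At $(p_j,t_j)$ this says $1\le C/\rho_1$, which is false for large $\rho$.
\end{proof}

Without symmetry there is no cusp to follow. The distribution function of $H$ takes its place, and the isoperimetric inequality supplies the diffusion.

\begin{proposition}[Iterated Logarithm Estimate]\label{lil}
Suppose $|A|$ is bounded. There is $C$ such that, whenever $s_{k+1}\le s_k/4$,
\[
\sum_k\exp\Big(-C\,\frac{V(T-s_k)^2}{s_k}\Big)<\infty .
\]
\end{proposition}

\begin{proof}
In the original parametrization, the probability measure $\bar\mu=\mu_t/|N_t|$ does not depend on $t$. Put $S(t)=C_0V(t)+\sqrt s$. If $C_0$ is large, then for every convex $\beta$ with $-1\le\beta'\le0$, \eqref{evol} gives
\begin{equation}\label{diss}
\frac d{dt}\Big(\int\beta(H)\,d\bar\mu+S\Big)\le-\int\beta''(H)|\nabla\log H|^2\,d\bar\mu-\frac1{2\sqrt s}.
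\end{equation}
For $h>0$, define
\[
W(h,t)=\int(h-H)_+\,d\bar\mu+S(t),\qquad Y(h,t)=\int_{\{H<h\}}H\,d\bar\mu,\qquad\cD(t)=\inf_{h>0}\frac{W(h,t)}h .
\]
By \eqref{diss} and approximation, $W-\sqrt s$ is nonincreasing in $t$. Proposition \ref{piece}(a) then gives $W\ge c_0h$ for some $c_0>0$. Thus $\cD$ is nonincreasing and $c_0\le\cD\le1$.

Fix $t$ near $T$, write $S=S(t)$, and put
\[
h_1=2S/c_0,\qquad K=C_1S^2/s,\qquad h_2=e^Kh_1,
\]
with $C_1$ to be chosen. We claim that
\begin{equation}\label{drop}
\cD(t)-\cD(T-s/4)\ge\frac{\sqrt s}{5h_2}.
\end{equation}
The right side is at least $c\exp(-(C_1+1)S^2/s)$, so summing \eqref{drop} proves the proposition.

\emph{Case I: $Y(h_2,t')>S(t')$ for some $t'\in[t,T-s/2]$.} Since $\partial_h(W/h)=(Y-S(t'))/h^2$ at time $t'$, the infimum defining $\cD(t')$ may be taken over $h\le h_2$. Between the times $t'$ and $T-s/4$, $W$ decreases by at least $\sqrt s/5$. This gives \eqref{drop}.

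\emph{Case II: $Y(h_2,t')\le S$ for all $t'\in[t,T-s/2]$.} For these times and $h\in[h_1,h_2]$,
\[
\bar\mu\{H<h\}\ge(W-S)/h\ge c_0/2 .
\]
Minkowski's formula $n|N_{t'}|=\int H\langle F,\nu\rangle$ gives $\int H\,d\bar\mu\ge c$. Since $H\le C$ and $Y$ is small, also $\bar\mu\{H\ge h\}\ge c$. The isoperimetric inequality on $N_{t'}$ is uniform by Lemma \ref{limit}, so the coarea formula yields
\[
\int_{\{h_1<H<h_2\}}|\nabla\log H|\,d\bar\mu\ge cK .
\]
Let $\beta(H)=K^{-1}\int_{h_1}^{h_2}(h-H)_+\,dh/h$. Then $\beta''=1/(KH)$ on $(h_1,h_2)$, and by the Cauchy--Schwarz inequality
\[
\int\beta''(H)|\nabla\log H|^2\,d\bar\mu\ge\frac{(cK)^2}{K\,Y(h_2,t')}\ge\frac{c^2K}S .
\]
For large $C_1$, the integral of this over $[t,T-s/2]$ exceeds $2S$. By \eqref{diss}, some $h\in[h_1,h_2]$ satisfies
\[
W(h,T-s/2)\le W(h,t)-2S\le h\,\bar\mu\{H(\cdot,t)<h\}-S .
\]
For every $h'>0$ we have $h'\bar\mu\{H(\cdot,t)<h\}\le\int(h'-H)_+\,d\bar\mu+Y(h,t)\le W(h',t)$. Hence $\bar\mu\{H(\cdot,t)<h\}\le\cD(t)$. Dividing the last display by $h$, we obtain $\cD(T-s/2)\le\cD(t)-S/h_2$, and \eqref{drop} follows.
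\end{proof}

\begin{proof}[Proof of Theorem \ref{general}]
Convergence follows from Lemmas \ref{bound} and \ref{limit}, and (i) is Proposition \ref{piece}(b) with $\Omega=N$. If $V/\sqrt s$ were bounded along a sequence of times, the series in Proposition \ref{lil} would diverge for a subsequence. If $V^2\le s\Lambda/(2C)$ for all small $s$, it would diverge for $s_k=4^{-k}$. Finally, $\max u=o(\sqrt{\Lambda/s})$ would imply $V=o(\sqrt{s\Lambda})$.
\end{proof}

In $\R^3$, a minimal piece which is not strictly stable must carry a definite amount of curvature. For smooth domains this is the theorem of Barbosa and do Carmo \cite{BdC}, whose argument we adapt to the set $Z$.

\begin{proof}[Proof of Corollary \ref{willmore}]
Since $6\pi<2\pi^2$, $N$ is a sphere by \cite{MN}. We may assume that $N_0$ is not round. By \eqref{evol},
\[
\frac d{dt}\int H^2\,d\mu=-2\int\big(|\nabla\log H|^2+|A|^2-\tfrac12H^2\big)\,d\mu\le0,
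\]
with strict inequality at $t=0$. Suppose $T<\infty$, and let $K=\frac12(H^2-|A|^2)$ be the Gauss curvature. By Lemma \ref{limit} and the Gauss--Bonnet theorem,
\[
\frac14\int_{N_T}H^2<6\pi,\qquad\int_{N_T}K=4\pi .
\]

Take $\psi$ from Theorem \ref{general}(i). It is not constant, because $N_T$ is not minimal. The Gauss map of $N_T$ is Lipschitz, and a.e.\ on $Z$ its differential is conformal with Jacobian $K=-|A|^2/2$. Define $q(\xi)=\sum_{\nu(p)=\xi}\psi(p)^2$ for a.e.\ $\xi\in S^2$. For a smooth $1$-form $\alpha$ on $S^2$, the area formula and Stokes' theorem give
\[
\Big|\int_{S^2}q\,d\alpha\Big|=\Big|\int_{N_T}2\psi\,d\psi\wedge\nu^*\alpha\Big|\le2\|\nabla\psi\|_2\Big(\int_{S^2}q|\alpha|^2\Big)^{1/2}.
\]
By duality, $\sqrt q\in W^{1,2}(S^2)$ and
\[
\int_{S^2}|\nabla\sqrt q|^2\le\int_{N_T}|\nabla\psi|^2\le2\int_{N_T}|K|\psi^2=2\int_{S^2}q .
\]
In particular $q\not\equiv0$. The first Dirichlet eigenvalue of a hemisphere is $2$, so spherical symmetrization shows that $\{q>0\}$ has area at least $2\pi$. Hence $\int_ZK\le-2\pi$. As $K\le H^2/4$,
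\[
\frac14\int_{N_T}H^2\ge\int_{N_T\setminus Z}K\ge6\pi,
\]
a contradiction. So $T=\infty$.

Each $N_t$ has Willmore energy less than $8\pi$ and is therefore embedded \cite{LY82}. A solution which exists and is embedded for all time becomes star-shaped \cite[Theorem 5]{H2}, and then converges to a round sphere after rescaling \cite{Ger,Urb}.
\end{proof}

On the torus the minimal set $Z$ is a band, while in general we have only shown that it has positive measure. We expect the stronger conclusion to hold without symmetry.

\begin{conjecture}
In the setting of Theorem \ref{general}, $N_T$ contains an open minimal hypersurface whose Jacobi operator has first Dirichlet eigenvalue zero.
\end{conjecture}

\end{document}
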